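\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,top=2.5cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\op}{Op}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\Ob}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\hinf}{O(h^\infty)}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\title[Resolvent estimates in strips in higher dimensions]{Resolvent estimates in strips for obstacle scattering in higher dimensions and exponential decay of the local energy}
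\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Dirichlet Laplacian outside finitely many strictly convex obstacles in $\R^n$ under the no-eclipse condition. We obtain a resonance-free strip with polynomial resolvent bounds, in every dimension and with no pressure condition, when the expansion along trapped rays is either bunched or dominated by one direction. Both conditions are automatic for $n=2$. In odd dimensions the local energy of waves then decays exponentially. The main new tool is a fractal uncertainty principle for non-conformal Cantor sets.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Spectral gap and resolvent estimates}

Let $n\ge2$ and $d=n-1$. Let $\Ob_1,\dots,\Ob_J\subset\R^n$ be bounded convex open sets whose boundaries are smooth, with positive principal curvatures. We assume Ikawa's \emph{no-eclipse condition}: if $i\notin\{j,k\}$, then $\overline{\Ob_i}$ is disjoint from the convex hull of $\overline{\Ob_j}\cup\overline{\Ob_k}$. Put $\Ob=\bigcup\Ob_j$ and $\Omega=\R^n\setminus\overline\Ob$, and let $R(\lambda)=(-\Delta_\Omega-\lambda^2)^{-1}$ be the Dirichlet resolvent. For $\chi\in C_c^\infty(\R^n)$, the operator $\chi R(\lambda)\chi$ extends meromorphically from $\im\lambda>0$ across the positive real axis, and its poles are the \emph{resonances} \cite[Chapter 4]{DZw}. In the plane, Vacossin proved the following.

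\begin{thm}[\cite{Va24}, {\cite[Theorem 2]{Va22}}]\label{thm1}
If $n=2$, there are $\gamma,\lambda_0>0$ such that $\chi R(\lambda)\chi$ is holomorphic and polynomially bounded for $\re\lambda\ge\lambda_0$, $-\gamma\le\im\lambda\le1$.
\end{thm}

For $n\ge3$, the classical result of this kind is due to Ikawa \cite{Ik}. It requires a thin trapped set, in the sense that the topological pressure $P(1/2)$ is negative (see also \cite{NZ}). Petkov and Stoyanov \cite{PS10} go slightly beyond the strip given by the pressure, under further dynamical assumptions. Fractal uncertainty principles \cite{DZa,BD} have removed the pressure condition in some higher-dimensional models: real hyperbolic manifolds, through Cohen's theorem \cite{Co}, complex hyperbolic manifolds \cite{Cu}, and anisotropic baker's maps \cite{JZZ}. As noted in \cite{JZZ}, these results do not apply to obstacles in $\R^3$, where the expansion rate depends on the direction. It also varies from one ray to another.

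Let $F$ be the billiard map on the coball bundle $B^*\partial\Ob$, and let $\T$ be the set of points at which all the iterates $F^k$, $k\in\mathbb Z$, are defined. It is a compact, locally maximal, totally disconnected hyperbolic set containing no glancing point \cite{Ik}, \cite[\S6]{NSZ}. Denote by $E_u,E_s$ its unstable and stable bundles, both of rank $d$, and put
\[
A_k(\rho)=dF^k(\rho)|_{E_u(\rho)},\qquad\rho\in\T .
\]
We consider two conditions. Neither depends on the choice of a metric.
\begin{itemize}
\item[(B)] \emph{Bunching.} For some $m\ge1$, $\|A_m(\rho)\|\,\|A_m(\rho)^{-1}\|^2<1$ on $\T$.
\item[(D)] \emph{Domination.} There is a continuous invariant splitting $E_u=E_{uu}\oplus E_{wu}$ with $\dim E_{uu}=1$ such that, for some $m\ge1$, $\|A_m|_{E_{wu}}\|<\|A_m|_{E_{uu}}\|$ on $\T$.
\end{itemize}
Condition (B) allows the largest expansion exponent along a ray to be anything below twice the smallest one. Condition (D) allows any ratio, provided one direction is always the fastest. Our main result is the following.

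\begin{thm}\label{thm2}
Let $n\ge2$ and assume {\rm(B)} or {\rm(D)}. There are $\gamma,\lambda_0,\sigma>0$ such that there is no resonance in the region
\[
\re\lambda\ge\lambda_0,\qquad-\gamma\le\im\lambda\le0,
\]
and in this region, for every $\chi\in C_c^\infty(\R^n)$,
\begin{equation}\label{main}
\|\chi R(\lambda)\chi\|_{L^2\to L^2}\le C_\chi\,|\lambda|^{-1+\sigma|\im\lambda|}\log|\lambda| .
\end{equation}
\end{thm}

For $n=2$ both conditions always hold, and we get a new proof of Theorem \ref{thm1}. For $n\ge3$ this is, to our knowledge, the first gap for obstacles under hypotheses that place no bound on the pressure. We do not treat scattering by a potential, which \cite{Va22} also covers in the plane.

\begin{rem}[Examples]
Condition (B) holds if $\kappa_{\max}\le2\kappa_{\min}\cos^2\varphi$ at every reflection of a trapped ray. Here $\varphi$ is the angle of incidence and $\kappa_{\min},\kappa_{\max}$ are the extreme principal curvatures. For balls this reads $\varphi\le\pi/4$. Indeed, in the wave front metric $A_1$ is $I+\ell B$ up to an isometry, where $\ell$ is the length of the flight and $B$ is the curvature operator of the unstable front. That operator is obtained from $0$ by iterating maps $B\mapsto B(I+\ell B)^{-1}+\Theta$, where $\Theta$ has spectrum in $[2\kappa_{\min}\cos\varphi,2\kappa_{\max}/\cos\varphi]$ (see \cite{Ik,PS10}). These maps preserve the property that the spectrum lies in some interval $[b,2b]$, and $1+2\ell b<(1+\ell b)^2$.

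For (D), take three unit discs with centres $c_i$ and replace them by the ellipsoids $|y-c_i|^2+\eps^2z^2<1$ in $\R^3$. The trapped rays lie in $\{z=0\}$, and the vertical exponent tends to $0$ with $\eps$. So (D) holds for small $\eps$, and it persists under perturbations that break the symmetry. The pressure is close to that of the discs. According to the numerical computations in \cite{Ba}, the latter is positive for an equilateral triangle of side less than about $2.83$.
\end{rem}

\begin{rem}[What remains open]
One expects Theorem \ref{thm2} to hold without (B) or (D); this is a case of \cite[Conjecture 3]{Zw17}. We do not prove this, and we know of no counterexample. Our reduction to an uncertainty principle (Proposition \ref{reduction}) needs neither condition. The difficulty is that the direction expanded fastest in the past of a ray may be the slowest one in its future. The stable and unstable slices of $\T$ may then look, at scale $h^{1/2}$, like families of mutually orthogonal lines, for which there is no uncertainty principle. Condition (D) excludes this. Condition (B) lets us work in cells large enough for these lines to end.
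\end{rem}

\subsection{Applications}\

\para{Decay of the local energy for the wave equation.}
Let $\mathcal H=\dot H^1_0(\Omega)\oplus L^2(\Omega)$ be the energy space and $\mathcal A(u_0,u_1)=(u_1,\Delta u_0)$ the skew-adjoint generator of the wave group.

\begin{thm}\label{thm3}
Let $n\ge3$ be odd and assume {\rm(B)} or {\rm(D)}. For all $R,\eps>0$ there are $C,c>0$ such that the Dirichlet wave $u$ with data $U_0\in D(|\mathcal A|^\eps)$ supported in $B(0,R)$ satisfies
\[
\int_{\Omega\cap B(0,R)}|\nabla u(t)|^2+|\partial_tu(t)|^2\le Ce^{-ct}\,\|(1+|\mathcal A|)^\eps U_0\|_{\mathcal H}^2,\qquad t\ge0 .
\]
\end{thm}

Since there are trapped rays, one cannot take $\eps=0$ \cite{Ra}.

\para{Resolvent estimates on the real line.}
Taking $\im\lambda=0$ in \eqref{main} extends the planar estimate of \cite{Va22}, which is the high-frequency input for the local smoothing estimates of \cite{Bu04}.

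\begin{cor}
Under {\rm(B)} or {\rm(D)}, $\|\chi R(\lambda)\chi\|\le C\lambda^{-1}\log\lambda$ for real $\lambda\ge\lambda_0$.
\end{cor}

\para{Ideas of the proof.}
As in \cite{Va22}, we use the reduction of \cite{NSZ} to an open quantum map $M$. The range of a high power of $M$ is carried by unstable manifolds, as in the hyperbolic parametrix of \cite{NZ}. We cut phase space into small round cells, in which the stable and unstable manifolds are straight, and obtain one uncertainty principle per cell. Related decompositions appear in \cite{DJN,Va24}. Under (D) we then apply the theorem of Bourgain and Dyatlov in the fast direction, an idea taken from \cite{DJe,ADM,Cu,JZZ}. Under (B) the slices of $\T$ need not be porous on lines, which is the hypothesis of \cite{Co}, and we prove a new uncertainty principle. It follows the induction on scales of \cite{BD}, with balls replaced by ellipsoids adapted to the dynamics. Total disconnectedness lets us replace the Beurling--Malliavin theorem by the Poisson inequality, in the spirit of Beurling's gap theorem \cite{Ko}.

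\para{Organization of the paper.}
Section \ref{s2} deduces Theorem \ref{thm2} from an estimate on open quantum maps. Section \ref{s3} reduces that estimate to an uncertainty principle, which is proved in Section \ref{s4}. Section \ref{s5} proves Theorem \ref{thm3}. The semiclassical calculus we use is listed in the appendix.

\section{Proof of Theorem \ref{thm2}}\label{s2}

\subsection{The estimate for open quantum maps}\

\para{Definitions.}
Let $Z$ be a compact manifold of dimension $d$ and $F$ a smooth exact symplectomorphism between open subsets of $T^*Z$. Let $\T$ be a compact, locally maximal, totally disconnected hyperbolic set for $F$. Conditions (B) and (D) make sense in this setting. An \emph{open quantum map supported in} $\mathcal U\subset T^*Z$ is a semiclassical Fourier integral operator of order $0$ associated with $F$, microlocalized in a compact subset of $\mathcal U\times\mathcal U$. Its amplitude is bounded in $C^\infty$ uniformly in $h$ and in any parameters. All estimates below are uniform in such parameters.

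\begin{prop}\label{crucial}
Assume {\rm(B)} or {\rm(D)}. There are a neighbourhood $\mathcal U$ of $\T$, an integer $m$ and $\beta>0$ such that every open quantum map $M$ supported in $\mathcal U$ satisfies, with $N=m\lceil\log_2(1/h)\rceil$,
\[
\|M^{2N}\|\le Ch^\beta\|M^N\|^2+\hinf .
\]
\end{prop}

This follows from Propositions \ref{reduction}, \ref{fupB} and \ref{fupD} below.

\subsection{Application to obstacle scattering}\

\para{Reduction to the boundary.}
Let $h=1/\re\lambda$ and $|\im\lambda|\le1$. Let $H_j(\lambda)v$ be the outgoing solution of $(\Delta+\lambda^2)u=0$ outside the single obstacle $\Ob_j$, with $u=v$ on $\partial\Ob_j$. Let $\M=\M(\lambda)$ be the operator on $L^2(\partial\Ob)$ with zero diagonal blocks and with $\M_{ij}v=-(H_jv)|_{\partial\Ob_i}$ for $i\ne j$.

A point $\rho$ of the closed coball bundle of $\partial\Ob_j$ defines an outgoing or tangent half-line. Let $\mathcal C$ be the compact set of pairs $(\rho',\rho)$ such that this half-line meets some $\partial\Ob_i$, $i\neq j$, with position and tangential direction $\rho'$. We use the following facts. They are proved in every dimension in \cite[\S6]{NSZ}, building on \cite[Appendix II]{Ge}, and are summarized in \cite[\S2.2]{Va22}.

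\begin{prop}\label{boundary}
For $h$ small, the following holds uniformly in $|\im\lambda|\le1$.
\begin{itemize}
\item[(a)] $\M$ is holomorphic in $\lambda$ and $\|\M\|\le h^{-C}$. If $I-\M$ is invertible, then $\lambda$ is not a resonance and $\|\chi R(\lambda)\chi\|\le C_\chi h^{-C}(1+\|(I-\M)^{-1}\|)$.
\item[(b)] $\M$ is compactly microlocalized, with wavefront relation contained in $\mathcal C$.
\item[(c)] Microlocally near $\T\times\T$, $\M$ is a Fourier integral operator of order $0$ associated with the billiard map, given by geometric optics.
\end{itemize}
\end{prop}

\para{Restriction to a neighbourhood of the trapped set.}
Shrink $\mathcal U$ so that (c) applies on $\mathcal U\times\mathcal U$. Take $\vartheta\in C_c^\infty(\mathcal U;[0,1])$ equal to $1$ near $\T$, and put $\Theta=\op(\vartheta)$ and $\M_1=\Theta\M\Theta$. Let $Q$ be an invertible pseudodifferential operator, bounded with bounded inverse, whose symbol on $\mathcal U$ is $(1-|\eta|^2)^{1/4}$. Then $M=Q\M_1Q^{-1}$ is an open quantum map.

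For a geometric optics solution $u=ae^{i\lambda\phi}$, the transport equation gives $\operatorname{div}(|a|^2\nabla\phi)=0$ to leading order. The flux of $u$ through the boundary has density $|u|^2(1-|\eta|^2)^{1/2}$. It is therefore multiplied by $e^{-2\ell\im\lambda}$ along a flight of length $\ell$, and $M^*M$ has principal symbol $\vartheta^2(\vartheta\circ F)^2e^{-2\ell\im\lambda}$. Hence $\|M\|\le e^{C\gamma}+O(h)$ for $\im\lambda\ge-\gamma$. For $\gamma$ small, Proposition \ref{crucial} gives
\begin{equation}\label{Msmall}
\|M^{2N}\|\le h^{\beta/2},\qquad-\gamma\le\im\lambda\le1 .
\end{equation}

Consider a chain $(\rho_k)_{k\in\mathbb Z}$ with $(\rho_{k+1},\rho_k)\in\mathcal C$ for all $k$. If one of its rays arrived tangentially, or on the far side of an obstacle, the next ray would continue it in a straight line. This is forbidden by the no-eclipse condition, so the chain is an orbit in $\T$. By compactness there is $K$ such that $\vartheta=1$ near $\rho_0$ for every finite chain $(\rho_k)_{|k|\le K}$. By (b), $I-\Theta$ becomes $\hinf$ when it is multiplied on each side by $K$ factors, each equal to $\M$ or $\M_1$.

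We have $\M-\M_1=(I-\Theta)\M+\Theta\M(I-\Theta)$ and
\[
\M^{k+2K}-\M^K\M_1^k\M^K=\sum_{j=0}^{k-1}\M^{K+k-1-j}(\M-\M_1)\M_1^j\M^K .
\]
For $k=O(|\log h|)$ the powers $\M_1^j$, $j\le k$, are polynomially bounded. Therefore
\[
\|\M^{k+2K}\|\le h^{-C'}\|M^k\|+\hinf\sum_{l<k}\|\M^l\|,
\]
with $C'$ independent of $k$. By induction, all the powers of $\M$ up to any time $O(|\log h|)$ are polynomially bounded, so the last term is $\hinf$. Take $k=2Np$ with a fixed integer $p>2(C'+1)/\beta$. By \eqref{Msmall}, $\|\M^{k+2K}\|\le1/2$. Hence $I-\M$ is invertible, with inverse
\[
(I+\M+\dots+\M^{k+2K-1})(I-\M^{k+2K})^{-1}.
\]

\para{End of proof.}
By (a), $f(\lambda)=\lambda\chi R(\lambda)\chi$ is holomorphic and $O(|\lambda|^b)$, for some $b>0$, when $\re\lambda$ is large and $-\gamma\le\im\lambda\le1$. By the spectral theorem, $\|f(\lambda)\|\le C/\im\lambda$ there when $\im\lambda>0$. We conclude by the maximum principle, as in \cite[Lemma 4.7]{Bu04}. For large real $\mu$ and $\sigma=b/\gamma$, the function
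\[
f(\lambda)\,e^{-(\lambda-\mu)^2}\mu^{-i\sigma(\lambda-\mu)}
\]
is $O(\log\mu)$ on the boundary of the rectangle $|\re\lambda-\mu|\le\mu/2$, $-\gamma\le\im\lambda\le1/\log\mu$. The same bound holds inside, and on the line $\re\lambda=\mu$ it gives \eqref{main}. \qed

\section{Reduction to an uncertainty principle}\label{s3}

\subsection{Preliminaries on the dynamics}

Since $\T$ is totally disconnected, it has a neighbourhood made of finitely many sets with disjoint closures, each lying over a coordinate chart. We cut microlocally to these sets and place the charts side by side in $\R^d$. Thus we may assume that $Z=\R^d$, and $\op$ is from now on the Weyl quantization.

The spaces $E_u(\rho)$ and $E_s(\rho)$ are Lagrangian, and the symplectic form identifies $E_s$ with $E_u^*$. Then $dF^{-k}|_{E_s(F^k\rho)}=A_k(\rho)^T$. So (B) and (D) hold for $F^{-1}$ when they hold for $F$. In case (D), the fast stable line is the annihilator of $E_{wu}$, and the slow stable space is the annihilator of $E_{uu}$.

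Replacing $F$ and $M$ by their $m$-th powers for a large $m$, we assume that the following holds on $\T$, for $F$ and for $F^{-1}$:
\begin{gather}
\|A_1^{-1}\|\le1/(8d),\label{n1}\\
\|dF|_{E_s}\|\,\|A_1^{-1}\|\,\|(dF)^{-1}\|\le1/4\quad\text{in case (B)},\label{n2}\\
\|A_1|_{E_{wu}}\|\le\tfrac12\|A_1|_{E_{uu}}\|\quad\text{in case (D)}.\label{n3}
\end{gather}
Now $N=\lceil\log_2(1/h)\rceil$. Let $\Lambda$ be an upper bound for $\|dF^{\pm1}\|$ near $\T$.

We use the standard properties of locally maximal hyperbolic sets \cite[\S\S6.4, 18.1, 19.1]{KH}. The local manifolds $W^u(\rho)$, $W^s(\rho)$ are smooth, uniformly in $\rho\in\T$. If $W^u(\rho)$ and $W^s(\rho')$ pass close to each other, they meet transversally at a point of $\T$. Pseudo-orbits near $\T$ are shadowed by orbits in $\T$. Finally, $E_u$ and $E_s$ are $\alpha$-H\"older on $\T$ for some $\alpha\in(0,1]$. The next lemma is also classical \cite{HPS}.

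\begin{lem}\label{lip}
Under {\rm(B)} one can take $\alpha=1$.
\end{lem}

\begin{proof}
For close points $\rho,\rho'\in\T$, write $E_u(\rho')$ as the graph of a map $E_u(\rho)\to E_s(\rho)$, and let $D(\rho,\rho')$ be its norm. Put $\mu=2\|dF(\rho)^{-1}\|\ge1$. Then $|\rho-\rho'|\le\mu|F\rho-F\rho'|$. Since $dF(\rho')=dF(\rho)+O(|\rho-\rho'|)$, \eqref{n2} gives
\[
D(F\rho,F\rho')\le(2\mu)^{-1}D(\rho,\rho')+C|\rho-\rho'| .
\]
For $t>0$, let $S_t<\infty$ be the supremum of $D(\rho,\rho')/(|\rho-\rho'|+t)$ over close pairs. A pair that is not the image of a close pair contributes at most a constant. So $S_t\le S_t/2+C$, with $C$ independent of $t$, and we let $t\to0$. The same argument applies to $E_s$.
\end{proof}

For $\rho\in\T$, choose an orthonormal basis of $E_u(\rho)$ and the dual basis of $E_s(\rho)$. This gives affine symplectic coordinates $(x,\xi)$ centred at $\rho$, uniformly bounded in $\rho$. In a small ball $B(\rho,\eps_0)$, the manifold $W^u(\rho)$ is a graph $\xi=g_\rho(x)$. Put $\psi_\rho(x)=(x,g_\rho(x))$, and define the slices
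\begin{align*}
X_\rho&=\{x(\rho'):\rho'\in\T\cap W^u(\rho),\ |\rho'-\rho|\le\eps_0/2\},\\
Y_\rho&=\{\xi(\rho'):\rho'\in\T\cap W^s(\rho),\ |\rho'-\rho|\le\eps_0/2\}.
\end{align*}
Let $\zeta_\rho=(\zeta_\rho^1,\dots,\zeta_\rho^d)$ be a bounded family in $C_c^\infty$ with $\zeta_\rho=\xi-g_\rho(x)$ on $B(\rho,\eps_0)$. For $I=(i_1,\dots,i_k)$ we write $|I|=k$ and $Z_\rho^I=\op(\zeta_\rho^{i_1})\cdots\op(\zeta_\rho^{i_k})$.

\subsection{Localization on unstable manifolds}

\begin{lem}\label{leaf}
If $\mathcal U$ is small enough, then $M^N=\sum_wM_w+\hinf$, with at most $h^{-C}$ terms. For each $w$ there is $\rho_w\in\T$ such that the range of $M_w$ is microlocalized in $B(\rho_w,\eps_0/4)$ and
\begin{equation}\label{leafest}
\|Z_{\rho_w}^IM_w\|\le C_{|I|}\,h^{|I|-C},
\end{equation}
where $C$ does not depend on $I$.
\end{lem}

\begin{proof}
Near $\rho\in\T$, the function $\zeta_{F\rho}\circ F$ vanishes on $W^u(\rho)$. By Hadamard's lemma $\zeta_{F\rho}\circ F=a_\rho\zeta_\rho$, where the matrix $a_\rho$ is uniformly smooth and $a_\rho(\rho)=A_1(\rho)^{-T}$. By \eqref{n1}, $\|a_\rho\|\le1/(4d)$ on $B(\rho,2\eps')$ for some $\eps'\ll\eps_0/\Lambda$.

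Write $M=\sum_iM_i+\hinf$, where $M_i=M\op(\chi_i)$ and the finitely many $\chi_i$ have small supports close to $\T$. Expand $M^N$ as a sum of products $M_w=M_{w_{N-1}}\cdots M_{w_0}$. Such a product is $\hinf$ unless $F(\supp\chi_{w_j})$ meets $\supp\chi_{w_{j+1}}$ for every $j$. In that case shadowing gives an orbit $\rho_j=F^j\rho_0$ in $\T$ with $\supp\chi_{w_j}\subset B(\rho_j,\eps')$, provided the supports are small enough. We put $\rho_w=\rho_N$.

Let $T$ be a Fourier integral operator associated with $F$, whose source is microlocalized in $B(\rho_j,\eps')$. By Egorov's theorem,
\[
\op(\zeta^i_{\rho_{j+1}})\,T=\sum_lT\op(a_{\rho_j}^{il})\op(\zeta^l_{\rho_j})+hT',
\]
where $T'$ is an operator of the same kind. Applying this $k=|I|$ times, we get
\[
Z^I_{\rho_{j+1}}M_{w_j}=\sum_{|L|\le k}h^{k-|L|}\,T_{IL}\,Z^L_{\rho_j},\qquad\|T_{IL}\|\le C_k .
\]
Fix $C_0\ge1+\max_i\|M_i\|$. For $|L|=k$ we have the better bound $\|T_{IL}\|\le C_0(4d)^{-k}+O_k(h)$, and there are $d^k$ such terms. Put $n_k(j)=\max_{|I|=k}\|Z^I_{\rho_j}M_{w_{j-1}}\cdots M_{w_0}\|$. Then $n_0(j)\le C_0^j$ and $n_k(0)\le C_k$, and for $k\ge1$ and $h\le h_k$,
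\[
n_k(j+1)\le C_02^{-k}n_k(j)+C_k\sum_{l<k}h^{k-l}n_l(j).
\]
Induction on $k$, and on $j$ for fixed $k$, gives $n_k(j)\le C_k'(2C_0)^j(h+2^{-j})^k$. For $j=N$ this is \eqref{leafest}.
\end{proof}

\subsection{Decomposition into cells}

Fix $\delta$ with $1/(2+\alpha)\le\delta<1/2$, and $\eps>0$. Put
\[
r=h^\delta,\qquad s=h^{1-\delta-\eps}.
\]
Then $r^{1+\alpha}\le h/r=h^\eps s$. For a constant $C_1$, let $X^h_\rho$ and $Y^h_\rho$ be the closed $s$-neighbourhoods of $X_\rho\cap B(0,C_1r)$ and $Y_\rho\cap B(0,C_1r)$. Set
\[
\mathcal N(h)=\sup_{\rho\in\T}\big\|\one_{X^h_\rho}(x)\,\one_{Y^h_\rho}(hD_x)\big\|_{L^2(\R^d)\to L^2(\R^d)} .
\]

\begin{prop}\label{reduction}
If $C_1$ is large enough, then $\|M^{2N}\|\le C\mathcal N(h)\|M^N\|^2+\hinf$.
\end{prop}

\begin{proof}
Take a partition of unity $(\chi_j)$ near $\overline{\mathcal U}$, bounded in $S_\delta$, where $\chi_j$ is supported in $B(z_j,r)$ and the $z_j$ lie on a grid of mesh comparable to $r$. Take real $\tilde\chi_j$, bounded in $S_\delta$, supported in $B(z_j,3r)$ and equal to $1$ on $B(z_j,2r)$. There are polynomially many cells, so
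\begin{equation}\label{cells}
M^{2N}=\sum_jM^N\op(\tilde\chi_j)\op(\chi_j)\op(\tilde\chi_j)M^N+\hinf .
\end{equation}
Below, $\chi',\chi'_i$ denote symbols bounded in $S_\delta$ and supported in $B(z_j,3r)$.

\emph{Step 1: distant manifolds.} Say that $w$ \emph{meets} the cell $j$ if $z_j\in B(\rho_w,\eps_0/2)$ and $\dist(z_j,W^u(\rho_w))\le4r$. We claim that otherwise $\op(\tilde\chi_j)M_w=\hinf$. This is clear if the first condition fails. If only the second fails, then $|\zeta|\ge cr$ on $B(z_j,3r)$, where $\zeta=\zeta_{\rho_w}$. For $\chi\in S_\delta$ supported in this ball, writing $\chi=\sum_i(\chi\zeta^i|\zeta|^{-2})\zeta^i$ gives
\[
\op(\chi)=r^{-1}\sum_i\op(\chi'_i)\op(\zeta^i)+hr^{-2}\op(\chi')+\hinf .
\]
We iterate $k$ times and use \eqref{leafest} to get $\|\op(\tilde\chi_j)M_w\|\le C_k(h/r^2)^kh^{-C}$. Since $\delta<1/2$, the claim follows.

The same argument applies to $M^*$, which is associated with $F^{-1}$. Hence we may discard every cell in \eqref{cells} that is not met by both an unstable and a stable manifold. For each remaining cell these two manifolds intersect, so there is $\rho\in\T$ with $|\rho-z_j|\le Cr$. We use the coordinates $(x,\xi)$ at $\rho$. Let $\Pi_j^-$ and $\Pi_j^+$ be the operators $\one_{X^h_\rho}(x)$ and $\one_{Y^h_\rho}(hD_x)$, transported by the corresponding metaplectic operator.

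\emph{Step 2: nearby manifolds.} Let $w$ meet the cell $j$. Then $W^u(\rho_w)$ intersects $W^s(\rho)$ at a point $\rho'\in\T$ with $|\rho'-\rho|\le Cr$. So $y=\xi(\rho')$ belongs to $Y_\rho\cap B(0,C_1r)$ if $C_1$ is large. Near $\rho$, the manifold $W^u(\rho_w)$ is a graph $\xi=g(x)$ with $g$ uniformly smooth. At $x(\rho')$ we have $g=y$ and, by H\"older continuity of $E_u$, $dg=O(r^\alpha)$. Therefore, on $B(z_j,3r)$,
\[
|\partial^\mu(g-y)|\le C_\mu r^{1+\alpha-|\mu|}\le C_\mu(h/r)\,r^{-|\mu|}\quad\text{for every multi-index }\mu .
\]
By Hadamard's lemma, $\xi-g(x)$ is a uniformly smooth matrix times $\zeta$. So for $\chi\in S_\delta$ supported in this ball and $1\le l\le d$,
\[
\op(\xi_l-y_l)\op(\chi)=\sum_i\op(\chi'_i)\op(\zeta^i)+(h/r)\op(\chi')+\hinf .
\]
Iterating and using \eqref{leafest}, we find
\[
\|\op(\xi_l-y_l)^k\op(\tilde\chi_j)M_w\|\le C_k(h/r)^kh^{-C}.
\]
Since $B(y,s)\subset Y^h_\rho$ and $s=h^{-\eps}h/r$, this gives $(I-\Pi_j^+)\op(\tilde\chi_j)M_w=\hinf$. We sum over $w$, and argue in the same way for $M^*$. This yields
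\[
(I-\Pi_j^+)\op(\tilde\chi_j)M^N=\hinf,\qquad M^N\op(\tilde\chi_j)(I-\Pi_j^-)=\hinf .
\]

\emph{Step 3: summation.} Put $B_j=\Pi_j^-\op(\chi_j)\Pi_j^+$. Then \eqref{cells} becomes
\[
M^{2N}=M^N\Big(\sum_j\op(\tilde\chi_j)B_j\op(\tilde\chi_j)\Big)M^N+\hinf .
\]
The operator $\sum_j\op(\tilde\chi_j)^2$ has a symbol bounded in $S_\delta$. By Cauchy--Schwarz, the sum in parentheses has norm at most $C\max_j\|B_j\|$. By Fourier inversion, $\op(\chi_j)$ is an integral of the operators $e^{ia\cdot x}e^{ib\cdot hD_x}$ against a measure of total mass $C\|\widehat{\chi_j}\|_{L^1}=O(1)$. The first factor commutes with $\Pi_j^-$ and the second with $\Pi_j^+$. Hence $\|B_j\|\le C\mathcal N(h)$.
\end{proof}

\section{The fractal uncertainty principle}\label{s4}

We now show that $\mathcal N(h)\le Ch^\beta$ for suitable $\delta$ and $\eps$. All constants are uniform in $\rho\in\T$. Statements about $X_\rho$ also hold for $Y_\rho$, with $F^{-1}$ in place of $F$.

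\subsection{Distortion and porosity}

Since $\T$ is compact and totally disconnected, it splits into finitely many compact pieces of arbitrarily small diameter. This implies:
\begin{itemize}
\item[(H)] For each $a>0$ there is $c>0$ such that every connected set of diameter at least $a$ contains a point at distance at least $c$ from $\T$.
\end{itemize}
Put $G_k=F^k\circ\psi_\rho$, so that $G_k(X_\rho)\subset\T$. For $p\in X_\rho$ define the Euclidean norms $|v|_{p,k}=|dG_k(p)v|$ on $\R^d$. By \eqref{n1},
\begin{equation}\label{growth}
8|v|_{p,k}\le|v|_{p,k+1}\le\Lambda|v|_{p,k}.
\end{equation}
In case (D), put also $\Lambda_k(p)=\|A_k(\psi_\rho(p))|_{E_{uu}}\|$.

\begin{lem}\label{dist}
There is $\eps_1>0$ such that the following holds for all $p\in X_\rho$ and $k\ge0$.
\begin{itemize}
\item[(a)] Under {\rm(B)}, $G_k(p+v)$ is defined for $|v|_{p,k}\le\eps_1$, and there
\[
|(dG_k(p+v)-dG_k(p))v'|\le\tfrac12|v'|_{p,k}\quad\text{for all }v'.
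\]
In particular $G_k$ is $2$-bi-Lipschitz on this ellipsoid for the norm $|\cdot|_{p,k}$.
\item[(b)] Under {\rm(D)}, the map $v\mapsto G_k(p+v/\Lambda_k(p))$ is defined and bounded in $C^2$ on $B(0,\eps_1)$.
\end{itemize}
\end{lem}

\begin{proof}
We use the following consequence of the chain rule. Suppose that maps $g_j$ are defined on a fixed ball, fix $0$, and satisfy $\|dg_j(0)\|\le1$ and $\sum_j\sup\|d^2g_j\|\le C$. Then their composition is defined and bounded in $C^2$ on a smaller fixed ball.

Let $\rho_j=G_j(p)$. Then
\[
G_k(p+v)=\psi_{\rho_k}\circ f_{k-1}\circ\dots\circ f_0\circ\iota(v),
\]
where $f_j=\psi_{\rho_{j+1}}^{-1}\circ F\circ\psi_{\rho_j}$ and $\iota(v)=\psi_{\rho_0}^{-1}\psi_\rho(p+v)$. The maps $f_j$ and $\iota$ fix $0$ and are uniformly $C^2$ local diffeomorphisms, and $df_j(0)=A_1(\rho_j)$.

(a) Put $B_j=A_{k-j}(\rho_j)$. By (B) and submultiplicativity, $\|B_j\|\|B_j^{-1}\|^2\le C\theta^{k-j}$ with $\theta<1$. The maps $g_j=B_{j+1}f_jB_j^{-1}$ thus satisfy $dg_j(0)=I$ and $\|d^2g_j\|\le C\theta^{k-j}$. Likewise $B_0\,\iota\,(B_0d\iota(0))^{-1}$ is bounded in $C^2$. So $G_k(p+v)$ is a $C^2$-bounded function of $u=B_0d\iota(0)v$. Since $|u|=|v|_{p,k}$, this gives (a).

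(b) Equip $E_u$ with the maximum of the norms of the components in $E_{uu}$ and $E_{wu}$, and write $\Lambda_j=\Lambda_j(p)$. By \eqref{n3}, $\|df_j(0)\|=\Lambda_{j+1}/\Lambda_j$. The maps $g_j(v)=(\Lambda_k/\Lambda_{j+1})f_j(\Lambda_jv/\Lambda_k)$ satisfy $\|dg_j(0)\|=1$ and $\|d^2g_j\|\le C\Lambda_j/\Lambda_k\le C8^{j-k}$. Also $\Lambda_k\iota(\cdot/\Lambda_k)$ is bounded in $C^2$. This gives (b).
\end{proof}

\begin{lem}\label{porous}
There are $\nu,t_0\in(0,1/4)$ with the following properties.
\begin{itemize}
\item[(a)] Under {\rm(B)}, let $L$ be any invertible matrix with $\|L\|\le t_0$. Then every ellipsoid $x+LB(0,1)$ contains an ellipsoid $x'+LB(0,\nu)$ disjoint from $X_\rho$.
\item[(b)] Under {\rm(D)}, let $e\in E_{uu}(\rho)$ be a unit vector, $p\in X_\rho\cap B(0,t_0)$ and $0<t\le t_0$. Then $B(p+t'e,\nu t)\cap X_\rho=\emptyset$ for some $|t'|\le t$.
\end{itemize}
\end{lem}

\begin{proof}
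(a) We may assume that $x+LB(0,1/2)$ contains a point $p\in X_\rho$. Let $k$ be maximal with $\sup_{|v|\le1}|Lv|_{p,k}\le\eps_1$. By \eqref{growth}, this supremum is at least $\eps_1/\Lambda$. By Lemma \ref{dist}, the map $v\mapsto G_k(p+Lv)$ is uniformly Lipschitz on $B(0,1)$, and the image of $B(0,1/4)$ has diameter bounded below. By (H), some $v_0\in B(0,1/4)$ is sent to a point at a fixed distance from $\T$. So $p+LB(v_0,\nu)$ misses $X_\rho$ for a fixed $\nu$.

(b) By continuity of the splitting, if $t_0$ is small then $d\psi_\rho(p)e$ has a component of length at least $1/2$ along $E_{uu}$. So $|dG_k(p)e|\ge c\Lambda_k(p)$ for all $k$. Let $k$ be maximal with $\Lambda_k(p)t\le\eps_1'$, where $\eps_1'\ll\eps_1$ is fixed. By Lemma \ref{dist}, the map $v\mapsto G_k(p+tv)$ is uniformly Lipschitz on $B(0,2)$, and the image of $[-1,1]e$ has diameter bounded below. We conclude with (H) as before.
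\end{proof}

\subsection{A unique continuation estimate}

The next lemma bounds a function on a set by its values on a surrounding shell. The spectrum is only assumed porous on balls. The Fourier transform here is the unitary, non-semiclassical one.

\begin{lem}\label{uc}
Let $\nu,\kappa,\eps_*\in(0,1)$ and $P\ge0$. There are $R,C_*\ge1$ with the following property. Let $V\subset U\subset B(0,1)$ be measurable sets with $V+B(0,\kappa)\subset U$. Let $\Sigma\subset\R^d$ be such that every ball of radius $t\in[1,R]$ contains a ball of radius $\nu t$ disjoint from $\Sigma$. If $g\in L^2(\R^d)$ and $\supp\hat g\subset\Sigma$, then
\[
\int_V|g|^2\le C_*\int_{U\setminus V}|g|^2+\eps_*\int_{\R^d}(1+|x|)^{-P}|g|^2 .
\]
\end{lem}

\begin{proof}
Call $S$ and $I$ the two integrals on the right, and put $\Phi=\widehat{\one_Vg}$. The constants $C,c,c'$ below do not depend on $R$.

\emph{Step 1: $\Phi$ decays exponentially away from $\Sigma$.} Fix a Schwartz function $\phi\ge0$ with $\supp\hat\phi\subset B(0,1)$, $\phi(0)=1$ and $\phi<1$ elsewhere. For integers $l\ge1$, put $\phi_l=\phi^l/\int\phi^l$. Since $\int\phi^l\ge C^{-1}l^{-d/2}$, we have $\phi_l(x)\le Ce^{-cl}\phi(x)$ for $|x|\ge\kappa/2$. The function $\chi_l=\phi_l*\one_{V+B(0,\kappa/2)}$ takes values in $[0,1]$ and has spectrum in $B(0,l)$. Outside $U\setminus V$ it satisfies
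\[
|\chi_l-\one_V|\le Ce^{-cl}(1+|x|)^{-P/2}.
\]
The Fourier transform of $\chi_lg$ vanishes where $\dist(\xi,\Sigma)>l$. By Plancherel,
\[
\int_{\dist(\xi,\Sigma)>l}|\Phi|^2\le\|(\chi_l-\one_V)g\|^2\le S+Ce^{-2cl}I .
\]
Also $\int|\Phi|^2\le CI$. Put $W(\xi)=\exp\big(c\min(\dist(\xi,\Sigma),R)\big)$. Summing over $l\le R$, we get
\begin{equation}\label{weighted}
\int|\Phi|^2W\le CI+C_RS .
\end{equation}

\emph{Step 2: the Poisson inequality.} For $\xi\in\R^d$ and a unit vector $e$, the function $z\mapsto\Phi(\xi+ze)$ is entire and $O(e^{|\im z|})$, because $V\subset B(0,1)$. So for $\im z\ne0$,
\[
\log|\Phi(\xi+ze)|\le|\im z|+\frac1\pi\int_\R\frac{|\im z|}{|t-z|^2}\log|\Phi(\xi+te)|\,dt .
\]
We average over $|z|=1$, use subharmonicity at $z=0$, and then average over $e$. This gives
\begin{equation}\label{poisson}
\log|\Phi(\xi)|\le1+\int\log|\Phi(\xi+\eta)|\,d\mu(\eta),
\end{equation}
where $\mu$ is a fixed probability measure on $\R^d$ with density at least $C^{-1}|\eta|^{-d-1}$ on $\{|\eta|\ge2\}$.

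\emph{Step 3: conclusion.} Fix $\xi$, and let $t\in[1,R]$ be a power of $2$. By the assumption on $\Sigma$, the annulus $3t\le|\eta|\le5t$ contains a ball of radius $\nu t/2$ on which $\log W(\xi+\eta)\ge c\nu t/2$. This ball has $\mu$-measure at least $(Ct)^{-1}$. The annuli are disjoint, so $\int\log W(\xi+\eta)\,d\mu(\eta)\ge c'\log R$. By \eqref{poisson} and Jensen's inequality,
\[
|\Phi(\xi)|^2\le e^2R^{-c'}\int\big(|\Phi|^2W\big)(\xi+\eta)\,d\mu(\eta).
\]
Integrating in $\xi$ and using \eqref{weighted}, we obtain $\int_V|g|^2\le e^2R^{-c'}(CI+C_RS)$. It remains to take $R$ large.
\end{proof}

\subsection{The bunched case}

By Lemma \ref{lip} we may take $\delta=1/3$, so that $s=h^{2/3-\eps}$.

\begin{prop}\label{fupB}
Assume {\rm(B)}. If $\delta=1/3$ and $\eps$ is small enough, then $\mathcal N(h)\le Ch^\beta$ for some $\beta>0$.
\end{prop}

\begin{proof}
We have $\|A_k\|\|A_k^{-1}\|^2\le C\theta^k$ with $\theta<1$, and $\|A_k^{-1}\|\ge\Lambda^{-k}$. So there is $\eta\in(0,1)$ with
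\begin{equation}\label{ecc}
\|A_k\|\le C\|A_k^{-1}\|^{-(2-\eta)}\quad\text{on }\T,\text{ for all }k\ge0.
\end{equation}
We choose $\eps>0$ such that $(1/3+3\eps)(2-\eta)<2/3-\eps$.

\emph{Step 1: a tree of cylinders.} Split $\T$ into finitely many compact pieces of diameter at most $\eps_2\ll\eps_1/\Lambda$. Choose $\kappa\in(0,\eps_2)$ such that distinct pieces are more than $16\kappa$ apart. A \emph{cylinder} $w$ of length $k$ is a nonempty set of the form
\[
\{p\in X_\rho:G_0(p),\dots,G_k(p)\text{ lie in prescribed pieces}\},
\]
the length being part of the data. If $p,p'\in w$, then $|p-p'|_{p,k}\le2\eps_2$. Indeed, by induction on $k$ and \eqref{growth} (or directly if $k=0$) this quantity is at most $\eps_1$, and then Lemma \ref{dist}(a) applies. By the same lemma, the norms $|\cdot|_{p,k}$ and $|\cdot|_{p',k}$ agree up to a factor $2$.

Pick $p_w\in w$, write $|\cdot|_w=|\cdot|_{p_w,k}$, and choose a matrix $L_w$ with $|L_wv|_w=|v|$. The \emph{size} of $w$ is the supremum of $|v|/|v|_{p,k}$ over $p\in w$ and $v\ne0$. Cylinders of length $0$ have size close to $1$. Increasing the length by one divides the size by a factor between $8$ and $2\Lambda$.

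Put $\tau=(2\Lambda)^{-2}$. For $j\ge1$, let $\mathcal W_j$ consist of the first cylinder of size at most $\tau^j$ along each branch. It is a partition of $X_\rho$ into cylinders of size between $\tau^j/(2\Lambda)$ and $\tau^j$. Each $w'\in\mathcal W_{j+1}$ lies in a \emph{parent} $w\in\mathcal W_j$, and is longer than $w$ by at least one and by at most a constant. Hence
\begin{equation}\label{child}
|\cdot|_{w'}\ge4|\cdot|_w .
\end{equation}
Moreover, some constant $C_2$ bounds both the number of children of a cylinder and $\#\mathcal W_1$. By \eqref{ecc},
\begin{equation}\label{frames}
\|L_w\|\le\tau^j,\qquad\|L_w^{-1}\|\le C\tau^{-(2-\eta)j},\qquad w\in\mathcal W_j .
\end{equation}

Let $V_w\subset U_w\subset\R^d$ be the closed $\kappa$- and $2\kappa$-neighbourhoods of $w$ for the norm $|\cdot|_w$. By \eqref{child}, $U_{w'}\subset V_w$ when $w$ is the parent of $w'$.

The sets $U_w$, $w\in\mathcal W_j$, are pairwise disjoint. Indeed, two distinct cylinders $w,w'\in\mathcal W_j$ prescribe different pieces at some time $k$. If $x\in U_w\cap U_{w'}$, then by Lemma \ref{dist}(a) the point $G_k(x)$ is within $8\kappa$ of both pieces, which is impossible. We put $U^j=\bigcup_{w\in\mathcal W_j}U_w$ and $U^0=\R^d$.

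\emph{Step 2: summing the weights.} Choose $P$ with $C_22^{-P}\le1/2$. We claim that
\begin{equation}\label{weights}
\sum_{w\in\mathcal W_j}(1+|x-p_w|_w)^{-P}\le C_3\sum_{i=0}^j2^{-i}\,\one_{U^{j-i}}(x).
\end{equation}
For $w\in\mathcal W_j$, let $w^i\in\mathcal W_{j-i}$ be its ancestor. Let $i$ be the least index with $x\in U_{w^i}$, and put $i=j$ if there is none. In either case $x\in U^{j-i}$. By disjointness, at most $C_2^i$ cylinders $w$ give the same value of $i$. If $i\ge1$, then $x\notin U_{w^{i-1}}$, and \eqref{child} gives $|x-p_w|_w\ge2^i\kappa$. This proves \eqref{weights}, with $C_3=\kappa^{-P}$.

\emph{Step 3: gain at one scale.} Let $R,C_*$ be given by Lemma \ref{uc} for the parameters $\nu/2$, $\kappa$, $P$ and $\eps_*=1/(6C_3)$. Let $j_0\le j\le j_1$ be the range of integers for which
\[
h^{1/3+3\eps}\le\tau^j\le h^{1/3+2\eps}.
\]
By \eqref{frames} and the choice of $\eps$, we have, uniformly for such $j$ and $w\in\mathcal W_j$,
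\begin{equation}\label{scales}
s\|L_w\|/h\to0,\qquad s\|L_w^{-1}\|\to0\qquad\text{as }h\to0 .
\end{equation}

Let $f\in L^2(\R^d)$ satisfy $f=\one_{Y^h_\rho}(hD_x)f$. The function $g(v)=f(p_w+L_wv)$ has spectrum in $\Sigma=h^{-1}L_w^TY^h_\rho$. A ball of radius $t\in[1,R]$ corresponds in the variable $\xi$ to a translate of $htL_w^{-T}B(0,1)$. The diameter of this ellipsoid tends to $0$ by \eqref{scales}. By Lemma \ref{porous}(a) for $Y_\rho$, our ball therefore contains a ball of radius $\nu t$ disjoint from $h^{-1}L_w^TY_\rho$. Thickening $Y_\rho$ by $s$ thickens this last set by at most $s\|L_w\|/h\to0$. So the concentric ball of radius $\nu t/2$ is disjoint from $\Sigma$.

Lemma \ref{uc} thus applies to $g$, and gives
\[
(C_*+1)\int_{V_w}|f|^2\le C_*\int_{U_w}|f|^2+\eps_*\int(1+|x-p_w|_w)^{-P}|f|^2 .
\]
Put $m_j=\int_{U^j}|f|^2$. We sum over $w\in\mathcal W_j$, using \eqref{weights} and the inclusion $U^{j+1}\subset\bigcup_wV_w$:
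\[
(C_*+1)\,m_{j+1}\le C_*m_j+\frac16\sum_{i=0}^j2^{-i}m_{j-i},\qquad j_0\le j\le j_1 .
\]

\emph{Step 4: iteration.} Put $q=(C_*+\frac12)/(C_*+1)\in[3/4,1)$, so that $\sum_{i\ge0}(2q)^{-i}\le3$. The bound $m_j\le q^{j-j_0}\|f\|^2$ is trivial for $j\le j_0$. By induction, the last inequality extends it up to $j=j_1$. By \eqref{scales}, $X^h_\rho\subset U^{j_1}$ for small $h$. Hence $\mathcal N(h)^2\le q^{j_1-j_0}$. Since $j_1-j_0\ge\eps|\log h|/|\log\tau|-2$, the proposition follows.
\end{proof}

\subsection{The dominated case}

A set $S\subset\R$ is \emph{$\nu$-porous on scales $a$ to $b$} if every interval of length $t\in[a,b]$ contains an interval of length $\nu t$ disjoint from $S$. We use the theorem of Bourgain and Dyatlov \cite{BD} in the form of \cite[Proposition 2.10]{DJN} (see also \cite[Proposition 5.3]{ADM}). It states that for $\nu>0$ and $0\le\gamma_1<1/2<\gamma_0\le1$ there are $\beta,C>0$ such that
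\begin{equation}\label{BD}
\|\one_S(x)\one_{S'}(hD_x)\|_{L^2(\R)\to L^2(\R)}\le Ch^\beta
\end{equation}
whenever $S$ and $S'$ are $\nu$-porous on scales $h^{\gamma_0}$ to $h^{\gamma_1}$.

\begin{prop}\label{fupD}
Assume {\rm(D)}. If $\eps$ is small enough and $\delta=1/2-2\eps$, then $\mathcal N(h)\le Ch^\beta$ for some $\beta>0$.
\end{prop}

\begin{proof}
Here $r=h^{1/2-2\eps}$ and $s=h^{1/2+\eps}$. Make a linear change of the coordinates $x$, and the dual change of $\xi$, so that $E_{uu}(\rho)$ is the $x_1$-axis with unit speed and $E_{wu}(\rho)=\{x_1=0\}$. The fast stable line is then the $\xi_1$-axis, and the slow stable space is $\{\xi_1=0\}$. Let $S$ and $S'$ be the projections of $X^h_\rho$ and $Y^h_\rho$ on the first coordinate. By Fubini's theorem, the norm defining $\mathcal N(h)$ is at most the left side of \eqref{BD}. By symmetry, it suffices to show that $S$ is porous on scales $h^{1/2+\eps/2}$ to $h^{1/2-\eps}$. As $s$ is much smaller than these scales, we may replace $S$ by the projection $S_0$ of $X_\rho\cap B(0,C_1r)$.

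Let $I$ be an interval whose length $t$ is in this range. We may assume that its middle third contains the first coordinate $p_1$ of a point $p\in X_\rho\cap B(0,C_1r)$. Let $k$ be the least integer with $2^{-k}\le h^{4\eps}$. Put $\rho'=F^k\rho$, $\mu=\Lambda_k(0)$ and $f=\psi_{\rho'}^{-1}\circ F^k\circ\psi_\rho$. Let $e\in E_{uu}(\rho')$ be the unit vector such that $A_k(\rho)$ sends the first basis vector to $\mu e$. By \eqref{n3} and Taylor's formula, for $|x|\le C_1r$,
\begin{equation}\label{flat}
f(x)=\mu x_1e+O(2^{-k}\mu r)+O(h^{-C\eps}r^2)=\mu x_1e+o(\mu t),
\end{equation}
if $\eps$ is small. Both $|f(p)|$ and $\mu t$ tend to $0$. By Lemma \ref{porous}(b) at $\rho'$, there is $t'$ with $|t'|\le t/4$ such that
\[
B\big(f(p)+\mu t'e,\ \nu\mu t/4\big)\cap X_{\rho'}=\emptyset .
\]
Now $f$ maps $X_\rho\cap B(0,C_1r)$ into $X_{\rho'}$. By \eqref{flat}, $S_0$ therefore misses the interval $|x_1-p_1-t'|\le\nu t/8$, which is contained in $I$.
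\end{proof}

This completes the proofs of Proposition \ref{crucial} and Theorem \ref{thm2}.

\section{Application to the local energy decay for the wave equation}\label{s5}

We prove Theorem \ref{thm3} by the contour deformation of \cite{Bu98} and \cite[\S3]{Va22}. For odd $n\ge3$, the cut-off resolvent is meromorphic on $\mathbb C$ and has no pole in $\im\lambda\ge0$ \cite[Chapter 4]{DZw}. Its norm is invariant under $\lambda\mapsto-\bar\lambda$. By Section \ref{s2}, after decreasing $\gamma$, it is holomorphic and polynomially bounded on the whole strip $-\gamma\le\im\lambda\le1$.

Choose $\chi_1,\chi\in C_c^\infty(\R^n)$ with $\chi_1=1$ near $\overline{\Ob}\cup\overline{B(0,R)}$ and $\chi=1$ near $\supp\chi_1$. The entries of $\chi(\mathcal A+i\lambda)^{-1}\chi$ are $\chi R(\lambda)\chi$ times powers of $\lambda$, up to constant factors and a multiplication operator. By elliptic estimates, this operator is $O((1+|\lambda|)^b)$ on $\mathcal H$ in the strip, for some $b$.

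Let $k\ge b+2$ be an integer and $U_0\in D(\mathcal A^k)$. Put $U=(I-\mathcal A)^k\chi_1U_0$. Then $U=\chi U$, and for $t\ge0$,
\[
\chi e^{t\mathcal A}\chi_1U_0=-\frac1{2\pi}\int_{\im\lambda=1/2}e^{-it\lambda}(1+i\lambda)^{-k}\,\chi(\mathcal A+i\lambda)^{-1}\chi U\,d\lambda .
\]
Moving the contour to $\im\lambda=-\gamma$ shows that $\chi e^{t\mathcal A}\chi_1$ has norm $O(e^{-\gamma t})$ from $D(\mathcal A^k)$ to $\mathcal H$. By conservation of energy, it has norm $O(1)$ on $\mathcal H$. By interpolation, it has norm $O(e^{-\gamma\eps t/k})$ from $D(|\mathcal A|^\eps)$ to $\mathcal H$, for $0<\eps\le k$. This proves the theorem. \qed

\appendix
\section{Tools of semiclassical analysis}

We refer to \cite[Chapters 4, 11 and 13]{Zw12} for the following facts. For $0\le\delta<1/2$, the class $S_\delta$ consists of the symbols on $T^*\R^d$ with $|\partial^\mu a|\le C_\mu h^{-\delta|\mu|}$. The operators $\op(a)$, $a\in S_\delta$, are uniformly bounded on $L^2$. If $a\in S_0$, then $\|\op(a)\|\le\sup|a|+O(h)$.

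Products are given by the Moyal expansion. In particular, if $a\in S_\delta$ has compact support and $b$ is in $S_0$ or is affine, then
\[
\op(a)\op(b)=\op(ab)+h^{1-\delta}\op(c)+\hinf,\qquad c\in S_\delta,\quad\supp c\subset\supp a,
\]
and similarly in the other order. The remainder has a symbol that is $\hinf$ in the Schwartz class. An affine symplectic change of coordinates is implemented exactly on Weyl operators by a unitary metaplectic operator.

Let $T$ be a compactly microlocalized Fourier integral operator of order $0$ associated with $F$. Then $T$ is uniformly bounded on $L^2$, $T^*$ is associated with $F^{-1}$, and $T^*T$ is pseudodifferential. For $a\in S_0$, Egorov's theorem gives $\op(a)T=T\op(a\circ F)+hT'$. Here $T'$ is a Fourier integral operator of order $0$ associated with $F$, with wavefront set contained in that of $T$.

\end{document}
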